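\documentclass[11pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem*{corollary*}{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Po}{\mathbb{H}}
\newcommand{\pro}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\WW}{\mathbf{W}}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\gen}{gen}
\DeclareMathOperator{\area}{area}
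\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Sym}{Sym}

\title{Finiteness of Kobayashi curves of bounded gonality\\ in Hilbert modular varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that the Kobayashi geodesics of bounded genus, or of bounded gonality, in all Hilbert modular varieties of a given dimension are uniformized by finitely many Fuchsian groups. We also show that their area is bounded linearly in terms of their genus. No bound on the discriminant or on the number of cusps is assumed. The same results hold in quaternionic Shimura varieties over fields of bounded degree. This extends the classical finiteness theorems for congruence groups to non-arithmetic groups with modular embedding, and in particular to lattice Veech groups.
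\end{abstract}

Rademacher conjectured that only finitely many congruence subgroups of $\SL_2(\Z)$ have genus zero. Dennin~\cite{Dn} proved this for every fixed genus, and Zograf~\cite{Z} deduced from Selberg's eigenvalue estimate that a congruence subgroup $\Gamma$ satisfies
\begin{equation}\label{eq:Zograf}
[\mathrm{PSL}_2(\Z):\Gamma]<128\,\bigl(\gen(\Po/\Gamma)+1\bigr),
\end{equation}
where $\gen$ denotes the genus. Spectral methods also bound the gonality from below (Abramovich~\cite{A}), and they apply to the other arithmetic Fuchsian groups (Long, Maclachlan and Reid~\cite{LMR}).

Modular curves belong to a much larger class, the \emph{Kobayashi curves} in Hilbert modular varieties~\cite{MV}. These are the algebraic curves $Y=\Po/\Gamma$ in $\Po^g/\SL(\OO_F\oplus\mathfrak a)$ that are covered by the graph of a holomorphic map $\Po\to\Po^{g-1}$, where $\Gamma$ is the stabilizer of the graph. Examples come from triangle groups~\cite{CW} and from Teichm\"uller curves~\cite{Mc,Mo}. In general $\Gamma$ is not arithmetic, and no classification is known. For non-compact Kobayashi curves of genus zero, Bogo~\cite{B} and Bogo and Li~\cite{BL} have recovered much of the arithmetic of the modular curve: integral solutions of Picard-Fuchs equations, lifts of partial Hasse invariants, and Deuring formulae. This raises the question of how many such curves there are.

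The purpose of this paper is to show that Rademacher's conjecture, and an inequality of the shape~\eqref{eq:Zograf}, hold for all Kobayashi curves. In the introduction we state the results for Hilbert modular varieties. In the text we allow arbitrary orders in quaternion algebras, which covers cocompact groups as well. We write $\chi(Y)$ for the orbifold Euler characteristic.

\begin{theorem*}[Theorem~\ref{thm:main}, Part 1]
For every $g$ there is a constant $c(g)$ such that every Kobayashi curve $Y$ in every Hilbert modular variety of dimension $g$ satisfies
\[
|\chi(Y)|\le c(g)\,\bigl(\gen(Y)+1\bigr).
\]
\end{theorem*}

\begin{theorem*}[Theorem~\ref{thm:main}, Part 2]
For every $g$ and $e$, the Kobayashi curves of gonality at most $e$ in Hilbert modular varieties of dimension $g$ are uniformized by finitely many Fuchsian groups, up to conjugation.
\end{theorem*}

Since $|\chi(Y)|\ge2\gen(Y)-2$, the first bound has the correct order of magnitude. The constants are not effective. The following consequence does not refer to an ambient variety.

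\begin{corollary*}[Corollary~\ref{cor:comm}]
The Fuchsian lattices of bounded genus with a modular embedding over a field of bounded degree form finitely many commensurability classes.
\end{corollary*}

It applies to lattice Veech groups, with no restriction on the translation surface. We also deduce that the Deuring formulae of~\cite{BL} involve finitely many sets of parameters in each dimension (Corollary~\ref{cor:Deuring}), and that almost all Kobayashi curves have finitely many points of given degree over any number field (Corollary~\ref{cor:points}).

The closest earlier results outside the arithmetic case are of three kinds. For the Weierstrass curves $W_D$ the genus can be computed, and Mukamel~\cite{Muk} determined those of genus zero. Finiteness is known when the \emph{area} is bounded; see Belolipetsky, Cosac, D\'oria and Teixeira Paula~\cite{BCDT}. Finally, curves of small genus have been studied in modular varieties of large level or discriminant by Bakker and Tsimerman~\cite{BT}, Rousseau and Touzet~\cite{RT} and Z.~Li~\cite{Li}. None of these results excludes, for instance, that the rational Hilbert modular surface of $\Q(\sqrt5)$ contains genus zero Kobayashi curves with arbitrarily many cusps.

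The proof has three parts. In Section~\ref{sec:kob} we show that in a sequence of counterexamples all Lyapunov exponents are bounded away from zero, and we place the curves in one fixed modular variety. This makes their normal bundles negative, at a rate proportional to $|\chi(Y)|$. In Section~\ref{sec:jets} we prove, by reduction modulo a large prime, an inequality of Vojta type (Theorem~\ref{thm:vojta}). In Section~\ref{sec:proof} we apply it to subvarieties of a symmetric power of the modular variety, where it contradicts the negativity of the normal bundles.

The idea of bounding degrees of curves by means of Witt jets, with exceptional curves confined to hypersurfaces of bounded degree, is due to OpenAI, in recent work on Vojta's conjecture. We know that work only through the account of Guo, Hou and Xie~\cite[Introduction]{GHX}. Theorem~\ref{thm:vojta} should be seen as a version of that geometric inequality, and we claim no priority for it. We prove it in full because we need uniformity in families, and the coefficient exactly $1$ in front of the number of boundary points. The proof uses the jet spaces of Greenberg and Buium~\cite{Gr,Bu}, Demailly's probabilistic count of jet differentials~\cite{De} in an algebraic form close to Cadorel's~\cite{Ca}, and a zero estimate modelled on those of Philippon~\cite{Ph} and Faltings~\cite{Fa}.

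\section{Kobayashi curves in Hilbert modular varieties}\label{sec:kob}

\subsection{Modular embeddings}
Let $F\subset\R$ be a totally real field, $B$ a quaternion algebra over $F$, and $\OO\subset B$ an $\OO_F$-order. Suppose that $B$ is split at exactly $g$ real places, the first being the given one. Fix corresponding embeddings $\sigma_1,\dots,\sigma_g\colon B\to M_2(\R)$. The group $\OO^1$ of units of norm one acts on $\Po^g$, and we identify it with its image under $\sigma_1$. For $B=M_2(F)$ and $\OO=\mathrm{End}(\OO_F\oplus\mathfrak a)$ the quotient is a Hilbert modular variety.

Let $\varphi=(\varphi_j)\colon\Po\to\Po^g$ be holomorphic with $\varphi_1(\tau)=\tau$. The group
\[
\Gamma=\{\gamma\in\OO^1:\ \varphi_j(\gamma\tau)=\sigma_j(\gamma)\varphi_j(\tau)\text{ for all }j\text{ and }\tau\}
\]
is discrete in $\SL_2(\R)$. If it is a lattice, we call the orbifold $Y=\Po/\Gamma$ a \emph{Kobayashi curve over $F$}. Its genus and gonality are those of the smooth compactification $\overline Y$, and $\area(Y)=2\pi|\chi(Y)|$. A Fuchsian lattice \emph{has a modular embedding over $F$} if it is conjugate to a subgroup of such a $\Gamma$.

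Put $\|\varphi_j'\|=|\varphi_j'|\im\tau/\im\varphi_j$. This is at most $1$ by the Schwarz-Pick lemma, and its mean square over $Y$ is the \emph{Lyapunov exponent} $\lambda_j$. For the hyperbolic Laplacian $\Delta=y^2(\partial_x^2+\partial_y^2)$ we have
\begin{equation}\label{eq:curv}
\Delta(-\log\im\varphi_j)=\|\varphi_j'\|^2\ \ge\ \mu:=\min_i\|\varphi_i'\|^2 .
\end{equation}

From now on $[F:\Q]\le d$, with $d$ fixed. If $\gamma\in\Gamma$ moves $\tau$ by at most $R$, then $\sigma_j(\gamma)$ moves $\varphi_j(\tau)$ by at most $R$. At the places where $B$ is ramified, the trace of $\gamma$ lies in $[-2,2]$. Therefore $\tr\gamma$ belongs to the \emph{finite} set $\cT_R$ of algebraic integers of degree at most $d$ whose conjugates are all bounded by $2\cosh(R/2)$. This gives the known finiteness for bounded area.

\begin{lemma}\label{lem:area}
The Kobayashi curves of bounded area have finitely many groups $\Gamma$, up to conjugation.
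\end{lemma}
\begin{proof}
The finiteness of $\cT_1$ bounds the orders of elliptic elements from above and the translation lengths of hyperbolic elements from below. Hence there are finitely many signatures, and by Mumford's compactness theorem in the form of~\cite{Be} the groups lie in a compact part of moduli space. So each $\Gamma$ has a bounded number of generators that move some point by a bounded distance. The traces of products of at most three generators then lie in a fixed finite set, and they determine $\Gamma$ up to conjugation in $\mathrm{GL}_2(\R)$.
\end{proof}

We call a sequence of Kobayashi curves \emph{exceptional} if $|\chi(Y)|\to\infty$ and either $\gen(Y)/|\chi(Y)|\to0$ or the gonality is bounded. The data $F,B,\OO$ may vary. Our goal is to show that no such sequence exists. We omit the index of the sequence from the notation, and constants do not depend on it.

\subsection{Short elements and Lyapunov exponents}
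An \emph{$R$-pair at $\tau$} is a pair $a,b\in\Gamma$ of elements that move $\tau$ by at most $R$ and satisfy $\tr[a,b]\ne2$. The last condition says that $a$ and $b$ have no common fixed point in $\pro^1(\C)$. Equivalently, $1,a,b,ab$ is a basis of $B$.

\begin{lemma}\label{lem:thin}
For an exceptional sequence there are $R,\kappa>0$ such that eventually
\[
\int_T\mu\ \ge\ \kappa\area(Y),
\]
where $T\subset Y$ is the set of points that have an $R$-pair. In particular $\lambda_j\ge\kappa$ for all $j$.
\end{lemma}
\begin{proof}
For a maximal cyclic subgroup $Z\subset\Gamma/\{\pm1\}$, let $U_Z(s)$ be the set of $\tau$ with $\sinh(\dist(\tau,\gamma\tau)/2)\le s$ for some $1\ne\gamma\in Z$. Let $m_s(\tau)$ be the number of $Z$ with $\tau\in U_Z(s)$. The area of $U_Z(s)/Z$ is
\[
2s,\qquad \frac{2\pi}{k}\Bigl(\sqrt{1+s^2/\sin^2(\pi/k)}-1\Bigr),\qquad 2\ell\sqrt{\max(0,\,s^2/\sinh^2(\ell/2)-1)}
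\]
when $Z$ is parabolic, elliptic of order $k$, or hyperbolic of length $\ell$, respectively. By unfolding, $s^{-1}\int_Ym_s$ is a nondecreasing function of $s$. We claim that $\int_Ym_s$ is at least a positive multiple of $\area(Y)$ for some fixed $s$.

If $\gen(Y)/|\chi(Y)|\to0$, there are eventually at least $|\chi(Y)|/2$ cusps and elliptic points. Each contributes at least $1/2$ to $\int_Ym_1$, and the claim follows.

Suppose instead that $t\colon\overline Y\to\pro^1$ has degree at most $e$. We use the following result of Grigor'yan, Netrusov and Yau~\cite{GNY}, which refines a construction of Korevaar. There are absolute constants $c>0$ and $C\ge1$ such that, for every finite non-atomic measure $\nu$ on the sphere and every $k\ge1$, there are $k$ disjointly supported Lipschitz functions $0\le\psi\le1$ with Dirichlet integral at most $C$ and $\int\psi^2d\nu\ge c\,\nu(\pro^1)/k$.

Apply this to the push-forward of the area, with $k=\lfloor c\area(Y)/(8Ce)\rfloor$, and pull the functions back to $Y$. They satisfy $\|\psi\|_2^2\ge\max(1,8\|\nabla\psi\|_2^2)$. So $\langle \exp(w\Delta)\psi,\psi\rangle\ge\exp(-w/8)$ for all $w>0$, by the spectral theorem and Jensen's inequality. At least half of them have support of area at most a constant $a$. The heat kernel $p_w$ of $\Po$ is $O(\exp(-w/4))$, so we can fix $w$, and then $\rho$, such that
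\[
a\sup p_w+\int_{\dist>\rho}p_w\ \le\ \frac{\exp(-w/8)}{2a}.
\]
The left side bounds $\exp(w\Delta)\psi$ at the centre of any embedded ball of radius $\rho$, and $\exp(w\Delta)\psi\le1$ everywhere. So each of these supports contains a set of area at least $\frac12\exp(-w/8)$ where the ball does not embed. On that set $m_{\sinh\rho}\ge1$. This proves the claim.

By monotonicity we can now fix $s$ with $\int_Ym_s\ge2\area(Y)$. Elements of distinct maximal cyclic subgroups have no common fixed point. So a point with $m_s(\tau)\ge2$ has an $R_0$-pair $(a,b)$, where $\sinh(R_0/2)=s$. An element $\gamma$ is determined by the traces of $\gamma,\gamma a,\gamma b,\gamma ab$, and these lie in $\cT_{3R_0}$ if $\gamma$ moves $\tau$ by at most $R_0$. Thus $m_s$ is uniformly bounded, and the points with an $R_0$-pair fill a positive proportion of $Y$.

Finally, at such a point $\tau$ the integral of $\mu$ over the ball of radius $1$ in $\Po$ is bounded below. Otherwise take a sequence of examples where it tends to zero, and conjugate in each factor so that $\tau=\varphi_j(\tau)=i$. Along a subsequence, the maps $\varphi_j$ and the matrices $\sigma_j(a),\sigma_j(b)$ converge, and one of the limit maps is constant. For this $j$ the limit matrices fix $i$, so they commute. This is impossible, since $\tr\sigma_j([a,b])$ lies in the finite set $\cT_{4R_0}\setminus\{2\}$. Averaging over $\tau$ proves the lemma with $R=R_0+2$.
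\end{proof}

\subsection{Reduction to a fixed modular variety}
We regard $\Po^q$ as the set of diagonal matrices in the Siegel space $\Po_q$.

\begin{proposition}\label{prop:fixed}
An exceptional sequence has a subsequence with the following property. There are a fixed domain $\DD$, equal to $\Po^q$ or $\Po_q$, a fixed arithmetic group $\cG$ acting on it, homomorphisms $\Gamma\to\cG$, and equivariant maps $\Phi\colon\Po\to\DD$ such that:
\begin{enumerate}
\item up to an automorphism of $\DD$, we have $\Phi=\mathrm{diag}(\varphi_{j_1},\dots,\varphi_{j_q})$ with $j_1=1$, and $\Gamma$ acts through $(\sigma_{j_1},\dots,\sigma_{j_q})$;
\item the map $Y\to\DD/\cG$ has bounded degree onto its image.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\widehat\Gamma$ be the stabilizer of $\Phi(\Po)$ in $\cG$. The other $\cG$-translates of $\Phi(\Po)$ meet it in a countable set. So for Part 2 it suffices to bound the index of the image of $\Gamma$ in $\widehat\Gamma$. We may assume that $B$ is always split or always a division algebra.

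\medskip\noindent\emph{The split case.} Conjugating by an element of $\mathrm{GL}_2(F)$ whose determinant has suitable signs, and then by $\SL_2(\R)^g$, we may assume that the $\sigma_j$ are the standard embeddings of $M_2(F)$. We use Zarhin's trick. Give $V=B=F^2\oplus F^2$ the symplectic form $\tr_{F/\Q}(\det\oplus\det)$. Let $L_0$ be a multiple of $\OO$ on which the form is integral. Its dual $L_0^\vee$ is also an $\OO$-module. Choose $m\ge1$ with $mL_0^\vee\subset L_0$. By the four-square theorem there is $Q\in M_4(\Z)$ with $Q^tQ\equiv-1\bmod m$. The $\OO$-module
\[
L=\{(x,y)\in(L_0^\vee)^4\oplus(L_0^\vee)^4:\ y-Qx\in L_0^4\}
\]
is integral and contains $L_0^8$ with index $[L_0^\vee:L_0]^4$, so it is unimodular. This gives Part~1, with $q=16g$ and $\cG=\mathrm{Sp}(L)\simeq\mathrm{Sp}_{2q}(\Z)$.

The group $\widehat\Gamma$ acts properly on $\Phi(\Po)$ and contains the lattice $\Gamma$. Hence it has a normal subgroup $\Gamma_0\subset\Gamma$ of finite index. It acts by conjugation, through a finite group, on the centralizer of $\Gamma_0$ in $\mathrm{End}(L)$. This centralizer has bounded rank, so by Minkowski's theorem the finite group has bounded order. An element of the kernel commutes with $\mathrm{End}_B(V^8)$ and therefore lies in $B$. It is symplectic and preserves $L\cap(0\oplus V^4)=L_0^4$. So it lies in $\OO^1$, and hence in $\Gamma$.

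\medskip\noindent\emph{The division case.} Here $Y$ is compact. We use the repulsion of special subvarieties, in the spirit of~\cite{BT,Li}. Let $F_0\subset\R$ be a field of maximal degree contained in infinitely many of the fields $F$, and pass to these. Then any given number outside $F_0$ is eventually outside $F$. So for each $R'$ we eventually have $\cT_{R'}\cap F\subset F_0$.

Call an algebra $A=F_0[a,b]\subset B$ \emph{small} if $(a,b)$ is an $R$-pair, with $R$ as in Lemma~\ref{lem:thin}. Eventually every small $A$ is a quaternion division algebra over $F_0$, with the order $\Lambda=\OO_{F_0}[a,b]\subset\OO$. The traces of $a,b,ab$ determine $(\Lambda,a,b)$, so these triples have finitely many isomorphism types. Write $i\sim j$ if $\sigma_i$ and $\sigma_j$ agree on $F_0$. In that case let $h_{ij}\in\mathrm{PGL}_2(\R)$ conjugate $\sigma_j|_A$ to $\sigma_i|_A$. Define
\[
u_A(z)=\log\sum_{i\sim j}\frac{|z_i-h_{ij}z_j|^2}{|\im z_i\,\im h_{ij}z_j|},\qquad z\in\Po^g .
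\]
Each summand is $4\sinh^2(\rho/2)$ or $4\cosh^2(\rho/2)$, where $\rho$ is the distance from $z_i$ to whichever of $h_{ij}z_j$ and its conjugate lies in $\Po$. We have $u_{\gamma A\gamma^{-1}}(\gamma z)=u_A(z)$, and three further properties.

(i) If $u_A\circ\varphi\not\equiv-\infty$, then $\Delta(u_A\circ\varphi)\ge2\mu$. This follows from~\eqref{eq:curv} and the convexity of $\log\sum\exp$. Moreover $|\nabla(u_A\circ\varphi)|\le C$ wherever $u_A\circ\varphi\ge0$, by the Schwarz-Pick lemma.

(ii) If $A$ comes from an $R$-pair at $\tau$, then $u_A(\varphi(\tau))\le C$. Indeed, the points of $\Po$ moved at most $R$ by both $\sigma_i(a)$ and $\sigma_i(b)$ form a compact set, since these matrices have no common fixed point on the boundary. There are finitely many such sets up to isometry.

(iii) For fixed $R'$, the sets $\{u_A\le R'\}$ are eventually pairwise disjoint. Indeed, $\Lambda^1$ acts cocompactly on the product of one factor $\Po$ from each class of indices. So if $u_A(z)\le R'$, we can conjugate $(a,b)$ by $\Lambda^1$ so that both elements move $z$ by at most $C(R')$. Suppose that $z$ also lies in the set for $A'$, and choose $(a',b')$ likewise. For $x\in\{1,a,b,ab\}$ the traces of $a'x$ and $b'x$ have bounded conjugates, so they eventually lie in $F_0$. As the trace form is nondegenerate, $a',b'\in A$, and $A'=A$.

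Suppose that no $u_A\circ\varphi$ is identically $-\infty$. Take $R'>C$ and a smooth nondecreasing function $\theta$, with $\theta(u)=u$ for $u\le R'$, constant for $u\ge2R'$, and with $|\theta''|\le2/R'$. By (iii) for $2R'+1$, the functions $\theta(u_A\circ\varphi)$ on the sets $\{u_A\circ\varphi\le2R'\}$, extended by the constant $\theta(2R')$, define a function $v$ on $Y$. By (i), (ii) and Lemma~\ref{lem:thin},
\[
0=\int_Y\Delta v\ \ge\ \bigl(2\kappa-2C^2/R'\bigr)\area(Y).
\]
This is false for large $R'$.

So eventually there is a small $A$ with $\varphi_i=h_{ij}\varphi_j$ for all $i\sim j$. By (iii), $\Gamma$ normalizes $A$ and its order $\Lambda'=A\cap\OO$. Since $\Lambda'\supset\Lambda$, we may assume that $\Lambda'$ and its real splittings are constant up to isomorphism. Let $\Phi$ consist of one $\varphi_j$ from each class, starting with $\varphi_1$. Let $\cG$ be the group of $\OO_{F_0}$-algebra automorphisms of $\Lambda'$ that preserve the orientation of each factor. It contains $\Lambda'^1/\{\pm1\}$ with finite index, and an element of $\Lambda'^1$ that stabilizes $\Phi(\Po)$ lies in $\Gamma$. This bounds the index.
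\end{proof}

\section{Jet differentials modulo $p$}\label{sec:jets}
This section is independent of the previous one. We abbreviate ``simple normal crossings'' to snc.

\begin{theorem}\label{thm:vojta}
Let $\mathcal X\to\cB$ be a smooth projective morphism of complex varieties with connected fibres of dimension $r\ge2$. Let $\mathcal D$ be a relative snc divisor, $H$ a relatively very ample line bundle, and $\varepsilon>0$. There are an integer $A$ and a dense open subset of $\cB$ with the following property. Let $(X,D)$ be a fibre over this subset, and let $f\colon C\to X$ be a map from a smooth projective curve whose image lies neither in $D$ nor in a member of $|AH|$. Then
\[
\deg f^*(K_X+D)\ \le\ \#f^{-1}(D)+\varepsilon\deg f^*H+A\gen(C),
\]
where the points of $f^{-1}(D)$ are counted without multiplicity.
\end{theorem}

We will construct a jet differential that vanishes to high order along the reduction of any curve violating the inequality. A zero estimate then shows that such a curve lies in a hypersurface of bounded degree.

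\subsection{Witt jets}
Let $p$ be an odd prime, $k=\overline{\mathbb F}_p$ and $W=W(k)$. Fix $n\ge1$, and let $\WW(R)$ be the ring of Witt vectors of length $n+1$ over a $k$-algebra $R$. For a smooth $W$-scheme $X$ of relative dimension $r$, the \emph{jet space} $JX$ is the $k$-scheme with $JX(R)=X(\WW(R))$. The image of a jet in $X_k$ is its \emph{base point}. A function $h$ on $X$ gives a Witt vector $(h_0,\dots,h_n)$ of functions on $JX$. The kernel of $\WW(R)\to R$ is nilpotent. So if $x=(x^1,\dots,x^r)\colon U\to\Aff^r$ is \'etale, then $JU=U_k\times\Aff^{rn}$, with fibre coordinates $x^i_j$ for $1\le j\le n$. We call $j$ the \emph{level} of $x^i_j$.

Let $D$ be a relative snc divisor. A \emph{chart} is an affine open set $U$ with \'etale coordinates such that $D\cap U=\{x^1\cdots x^r=0\}$; some of the $x^i$ may be units. If $h$ is invertible outside $D$, put $u_j(h)=h_j/h_0^{p^j}$. The vector $(1,u_1(h),\dots,u_n(h))$ is the Witt vector of $h$ divided by the Teichm\"uller lift $[h_0]$, so it is multiplicative in $h$. We give $x^i_j$ and $u_j(x^i)$ the \emph{weight} $jp^j$, and functions on $U_k$ the weight $0$.

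\begin{lemma}\label{lem:chain}
For \'etale coordinates $x$ and a regular function $h$, we have
\[
h_j=\sum_i(\partial_ih)^{p^j}x^i_j+Q_j\qquad(j\ge1),
\]
where $Q_j$ is a polynomial over $\OO(U_k)$, of weight at most $jp^j$, in the $x^i_l$ with $l<j$. In a chart, for $h$ invertible outside $D$, we have likewise
\[
u_j(h)=\sum_i(x^i\partial_ih/h)^{p^j}u_j(x^i)+Q_j',
\]
with $Q_j'$ such a polynomial in the $u_l(x^i)$.
\end{lemma}
\begin{proof}
The Witt vectors whose $j$-th component has weight at most $jp^j$ for all $j$ form a $W$-algebra. This follows from the homogeneity of the addition polynomials and from the identity $V^i[a]\cdot V^j[b]=V^{i+j}[a^{p^j}b^{p^i}]$, where $V$ is the Verschiebung. This algebra contains the vectors of the $x^i$, so by \'etale lifting it contains that of $h$. The term of level $j$ is given by Taylor's formula, since the image of $V^j$ has square zero modulo that of $V^{j+1}$. For the second formula, write $h$ locally as a unit times a monomial in the $x^i$, and use multiplicativity.
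\end{proof}

Thus the algebras $\OO(U_k)[u_j(x^i)]$ glue to a sheaf $\cA=\cA_{X,D}$ on $X_k$. The elements of weight at most $M$ form a vector bundle $\cA^M$, compatible with pull-back under morphisms of pairs. Order the monomials lexicographically by their degrees $a_n,\dots,a_1$ in the variables of each level. By the lemma this defines a filtration of $\cA^M$ with quotients
\begin{equation}\label{eq:graded}
S^a\Omega=\bigotimes_j\Sym^{a_j}(\mathrm{Fr}^{j*}\Omega),\qquad\Omega=\Omega^1_{X_k}(\log D),\qquad\sum_jjp^ja_j\le M,
\end{equation}
where $\mathrm{Fr}$ is the absolute Frobenius. The leading part of a nonzero section is its \emph{symbol}.

Sections of $\cA$ are rational functions on $JX$. Their \emph{pole order} along a component of $D$ is measured along its preimage in $JX$. For the monomial with exponents $\alpha=(\alpha^i_j)$, the pole order along $x^i=0$ is
\[
m_i(\alpha)=\sum_jp^j\alpha^i_j ,
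\]
which is at most the weight.

We also need an order of vanishing. Let $\xi\in JX(K)$ for a field $K\supset k$. Choose \'etale coordinates $x$ and units $c^i\in\WW(K)$. The equations $x^i=x^i(\xi)+c^iz^i$, with Witt vectors $z^i=(z^i_0,\dots,z^i_n)$, parametrize the formal neighbourhood of $\xi$. We give $z^i_j$ the \emph{size} $p^j$, and extend this additively to monomials. For a function $P$ near $\xi$, let $\ord_\xi P$ be the least size of a monomial in its expansion in $z$. The \emph{initial form} of $P$ is the lexicographically leading part of the terms of least size, with degrees $a_n,\dots,a_0$.

\begin{lemma}\label{lem:order}
The order does not depend on $x$ or on the $c^i$. If $z^i_j$ is identified with $\mathrm{Fr}^{j*}(dx^i/c^i_0)$, the initial form is a well-defined element of the fibre of $S^a\Omega^1_{X_k}$ at $\xi$, and $\sum_{j=0}^np^ja_j=\ord_\xi P$.
\end{lemma}
\begin{proof}
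Let $I_s\subset\WW(K[[z]])$ consist of the vectors whose $j$-th component has only monomials of size at least $sp^j$. By homogeneity these are ideals, and $I_1^2\subset I_2$. By uniqueness of \'etale lifts, the deformed point equals $\xi$ modulo $I_1$. For another system of parameters $z'$, Taylor's formula therefore gives $z'\equiv Gz\bmod I_2$, where $G\in\mathrm{GL}_r(\WW(K))$ lifts the Jacobian matrix $G_0$ between the two cotangent bases. So $z'_j$ is the sum of $G_0^{(p^j)}z_j$, a polynomial of size exactly $p^j$ in the variables of lower level, and terms of larger size. Both claims follow.
\end{proof}

\subsection{A zero estimate}
On the additive group $J\Aff^r$ we give the coordinate $x^i_j$ the size $p^j$, for $0\le j\le n$.

\begin{proposition}\label{prop:zero}
Let $0<\eta\le1$, $\nu=r(n+1)$ and $A_0=\nu!\,((\nu+1)/\eta)^\nu$, and assume $p>A_0$. Let $Q\ne0$ be a polynomial on $J\Aff^r$ of size at most $\Lambda$, where $\Lambda>0$. If $\ord_\xi Q\ge\eta\Lambda$, then the base point of $\xi$ lies on a hypersurface of $\Aff^r_k$ of degree at most $A_0$.
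\end{proposition}
\begin{proof}
Put $\beta=\eta\Lambda/(\nu+1)$, and write $Q(x+z)=\sum Q_\alpha(x)z^\alpha$, using Witt addition. All $Q_\alpha$ have size at most $\Lambda$. Let $\mathfrak a_l$ be the ideal generated by the $Q_\alpha$ for which $z^\alpha$ has size less than $l\beta$. For $1\le l\le\nu+1$, the zero sets of these ideals form a decreasing chain of proper closed sets containing $\xi$. Comparing dimensions, we find an irreducible $Z\ni\xi$ that is a component of both $V(\mathfrak a_l)$ and $V(\mathfrak a_{l+1})$ for some $l$. Let $c\ge1$ be its codimension and $(\OO_Z,\mathfrak m)$ the local ring of $J\Aff^r$ at its generic point. Let $Z_m$ be the closure of the projection of $Z$ to the levels $\le m$, and let $b_m$ be the codimension of $Z_m$. It suffices to show that $b_0\ge1$ and $\deg Z_0\le A_0$.

\emph{Transverse directions.} The invariant vector fields $\partial^i_j=\partial/\partial z^i_j|_{z=0}$ span the dual of $\mathfrak m/\mathfrak m^2$. Choose a basis among them, taking as many as possible of level $0$, then of level $1$, and so on. Let $I$ be its index set, and let $c_m$ be the number of its elements of level $\le m$. The equations of $Z_m$ show that $c_m\ge b_m$.

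We claim that $c_0\ge1$. The dual invariant forms are $\omega_j=\sum_{s\le j}x_s^{p^{j-s}-1}dx_s$, where we drop the index $i$. They are the reductions of $p^{-j}$ times the differentials of the ghost components. The Cartier operator sends $\omega_j$ to $\omega_{j-1}$ and kills $\omega_0$. Dually, $\partial_j^p=\partial_{j+1}$. So if all fields of level $0$ preserved $\mathfrak m$, then all $\partial^i_j$ would, contradicting $c\ge1$.

\emph{Lower bound for the multiplicity.} Expand functions at the generic point of $Z$ in the variables indexed by $I$. This gives a local homomorphism
\[
\OO_Z\longrightarrow k(Z)[[z_I]]/(\text{monomials of size}\ge\beta).
\]
It is onto, because it is onto on residue fields and on cotangent spaces. It kills $\mathfrak a_l$, because $Z\subset V(\mathfrak a_{l+1})$ and Witt addition is homogeneous for the size. Let $w_I$ be the product of the sizes of the variables in $I$. Counting monomials, we get
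\[
\mathrm{length}(\OO_Z/\mathfrak a_l)\ \ge\ \beta^c/(c!\,w_I).
\]

\emph{Upper bound.} Choose a transcendence basis of $k(Z)$ among the $x^i_j$, again level by level. Let $\delta$ be the degree of $k(Z)$ over the field $K'$ that it generates. The set $I'$ of the remaining $c$ variables has exactly $b_m$ elements of level $\le m$. We may assume that a general linear change of coordinates over $W$ was made at the start, since this preserves sizes and orders. Then $\delta\ge\deg Z_0$.

Over $K'$, the variety $Z$ is an isolated zero of $\mathfrak a_l$ with residue degree $\delta$. Substitute $x^i_j=(y^i_j)^{p^j}$ for the variables in $I'$. This is a flat cover of degree $w_{I'}$, and it turns sizes into degrees. B\'ezout's inequality for $c$ general combinations of the generators gives
\[
\delta\cdot\mathrm{length}(\OO_Z/\mathfrak a_l)\ \le\ \Lambda^c/w_{I'}.
\]
Since $w_{I'}/w_I=p^{\sum_m(c_m-b_m)}$, the two bounds yield $\delta\,p^{\sum_m(c_m-b_m)}\le A_0<p$. Hence $b_0=c_0\ge1$ and $\deg Z_0\le A_0$.
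\end{proof}

\subsection{Construction of jet differentials}
We return to the family of Theorem~\ref{thm:vojta}, and assume $\varepsilon<1$. We are free to shrink $\cB$, to replace it by a finite \'etale cover, and to replace $H$ by a multiple. So any finite number of constructions on the geometric generic fibre extend over $\cB$, and then over a model of $\cB$ of finite type over $\Z$. In this subsection $(X,D)$ is the fibre over a $W$-point of this model, and cohomology is taken on special fibres. \emph{Constants do not depend on $p$ or on the $W$-point}, except that ``$M$ large'' may depend on both. We use several times the bound $h^0(Z,mH')\le m^s\deg Z+s$, valid for an integral variety $Z$ of dimension $s$ with a very ample bundle $H'$.

Choose a smooth projective birational model $\pi\colon\widehat X\to X$ on which $\pi^*\Omega$ has a filtration with line bundle quotients $L_1,\dots,L_r$. Choose $\widehat H$ such that $\widehat H$ and all $\widehat H\pm L_i$ are very ample. We may assume that $\pi^*H-\widehat H$ is effective, and that $H-D$ and $T_X(-\log D)\otimes H$ are globally generated.

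Fix a finite cover of $X$ by charts. Let $U$ be one of them, and let $0\ne v\in\Z_{\ge0}^r$, numbered so that $v_1>0$. Put $|v|=\sum v_i$. Let $U_v$ be the base change of $U\to\Aff^r$ by
\[
\Aff^1\times\mathbb G_m^{r-1}\to\Aff^r,\qquad(s,y^2,\dots,y^r)\mapsto(s^{v_1},s^{v_2}y^2,\dots,s^{v_r}y^r).
\]
An arc with contact orders $v$ along $D$ lifts to an arc in $U_v$ transverse to $s=0$. For integers $n$ and $M$ put
\[
\ell_n=\sum_{j=1}^n\frac1j,\qquad N=\Bigl\lfloor\frac{M\ell_n}{nr+1}\Bigr\rfloor,\qquad b=\lceil\varepsilon N\rceil,\qquad L=bH-N(K_X+D).
\]

\begin{proposition}\label{prop:exist}
For every $R\ge1$ there is an $n$ such that, for $M$ large, there is a nonzero $P\in H^0(\cA^M\otimes L)$ whose pull-back to each $U_v$ with $|v|\le R$ has pole order at most $N+b$ along $s=0$.
\end{proposition}
\begin{proof}
\emph{Typical monomials.} Let $\alpha$ be uniformly distributed among the monomials of weight at most $M$, and let $\varrho$ be their number. As $M\to\infty$, the point $(jp^j\alpha^i_j/M)$ converges in distribution to a uniform point $(\zeta^i_j)$ of the simplex $\{\zeta\ge0,\ \sum\zeta^i_j\le1\}$. So the bounded variables $m_i(\alpha)/N$ converge jointly in distribution to
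\[
Y_i=\frac{nr+1}{\ell_n}\sum_j\frac{\zeta^i_j}{j},
\]
which does not depend on $p$. On the simplex, $\mathbb E\,\zeta=1/(nr+1)$ and $\mathbb E\,\zeta^l\le l!/(nr+1)^l$, and distinct coordinates are negatively correlated. Hence $\mathbb E\,Y_i=1$ and $\mathrm{Var}\,Y_i\le2/\ell_n^2$, and $\mathbb E\,Y_i^l\le l!$ by convexity. It follows that
\begin{equation}\label{eq:LLN}
Y_i\to1\quad\text{in every }L^l,\ l<\infty,\quad\text{as }n\to\infty .
\end{equation}

\emph{Number of sections.} Put $\psi=h^0-h^1$. For an exact sequence $0\to E'\to E\to E''\to0$ of coherent sheaves, we have
\[
\psi(E)\ge\psi(E')+\psi(E''),\qquad\psi(E')\ge\psi(E)-h^0(E'').
\]
By~\eqref{eq:graded}, $\pi^*\cA^M$ is filtered by the line bundles $\sum_im_i(\alpha)L_i$. Since $\sum L_i=\pi^*(K_X+D)$, we get
\[
h^0(\cA^M\otimes L)\ge\sum_\alpha\psi(L_\alpha),\qquad L_\alpha=b\widehat H+\sum_i(m_i(\alpha)-N)L_i .
\]
Let $\delta=\sum_i|m_i(\alpha)-N|$. Then $L_\alpha+\delta\widehat H$ is $b\widehat H$ plus a sum of very ample bundles, so it has $h^0\ge b^r/r!$. It has $h^1=0$ for $M$ large, by Fujita's theorem~\cite{Fu}: a sufficiently high power of an ample bundle has no higher cohomology after any nef twist. Now subtract a smooth member of $|\widehat H|$ from it $\delta$ times. Each step lowers $\psi$ by at most the number of sections of $(b+2\delta)\widehat H$ on that member. Thus
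\[
\psi(L_\alpha)\ge b^r/r!-C\delta(b+2\delta)^{r-1}.
\]
By~\eqref{eq:LLN}, for $n$ large and then $M$ large,
\begin{equation}\label{eq:many}
h^0(\cA^M\otimes L)\ \ge\ \frac{\varepsilon^r}{2\,r!}\,\varrho N^r .
\end{equation}

\emph{Number of conditions.} Choose a smooth projective compactification $X_v$ of $U_v$ that maps to $X$, such that the complement $D_v$ of $U_v\setminus\{s=0\}$ is snc. Let $E$ be a component of the closure of $\{s=0\}$. Let $V_m\subset H^0(\cA^M\otimes L)$ consist of the sections whose pull-back has pole order at most $m$ along $E$. Then $V_m/V_{m-1}$ injects into the space of sections over $E$ of $\cA^M_{X_v,D_v-E}\otimes L(mE)$.

Write the symbols of these sections in the generic basis $ds,dy^2,\dots,dy^r$. The pull-backs are sections of $\cA_{X_v,D_v}\otimes L$, so only monomials with $m_1(\alpha)\ge m$ occur. Fix an effective divisor $G$ on $E$ such that the local sections of $\Omega^1(\log(D_v-E))|_E$ have coordinates in $\OO_E(G)$ in this basis. Put $m(\alpha)=\sum_im_i(\alpha)$. Then the coefficient of $\alpha$ in a symbol is a section of $L(mE)|_E\otimes\OO_E(m(\alpha)G)$. For $0\le m\le m_1(\alpha)$, this bundle has at most $C(N+m(\alpha))^{r-1}$ independent sections, with $C$ independent of $n$. Summing over $\alpha$ and over $m>N+b$, we obtain
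\[
\operatorname{codim}V_{N+b}\ \le\ C\sum_{m_1(\alpha)>(1+\varepsilon)N}(N+m(\alpha))^r .
\]
By~\eqref{eq:LLN} and the Cauchy-Schwarz inequality, this is an arbitrarily small multiple of $\varrho N^r$, for $n$ large and then $M$ large. There are finitely many triples $(U,v,E)$, so the proposition follows from~\eqref{eq:many}.
\end{proof}

\begin{proposition}\label{prop:zeroX}
For every $n$ there is an $A$ such that the following holds for $p$ large and $M$ large. If $0\ne P\in H^0(\cA^M\otimes L)$ and $\ord_\xi P\ge b$, then the base point of $\xi$ lies on a member of $|AH|$.
\end{proposition}
\begin{proof}
Choose $r+1$ general sections of $H$. Together with $D$, their divisors form an snc divisor $D^+$. They define a finite flat map $\phi\colon X\to\pro^r$, with affine coordinates $x^1,\dots,x^r$. Let $\omega=\bigwedge d\log x^i$, a nonzero section of $K_X+D^+$. We may assume that the base point of $\xi$ lies outside $D^+$ and outside the zeros of $\omega$, since these have bounded degree.

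Let $y$ be a chart for $D^+$, and solve the equations of Lemma~\ref{lem:chain} for the $u_j(y^i)$. We find by induction that $\omega^{j^2p^j}u_j(y^i)$ is a polynomial in the $u(x)$ with regular coefficients and weight at most $jp^j$. Indeed, the terms of lower level contribute at most $(j-1)jp^j$ to the exponent of $\omega$, and the inverse Jacobian matrix contributes $p^j$. So $\omega^{nM}P$ is a polynomial in the $u(x)$ of weight at most $M$, with coefficients in $H^0(L+nM(K_X+D^+))$.

Multiplying by a nonzero section, we may take the coefficients in $H^0(CMH)$. Take the norm under $\phi$, and multiply by $(x_0^1\cdots x_0^r)^{M\deg\phi}$ to clear the denominators of the $u(x)$. The result is a nonzero polynomial $Q$ on $J\Aff^r$ of size at most $C'M$. Near $\xi$ the map $\phi$ is \'etale, and $\phi^*Q$ is a multiple of $P$. Hence $Q$ has order at least $b$ at $\phi(\xi)$. Since $b/M$ is bounded below, Proposition~\ref{prop:zero} applies.
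\end{proof}

\subsection{Restriction to curves}
\begin{proof}[Proof of Theorem~\ref{thm:vojta}]
Let $n(R)$ be given by Proposition~\ref{prop:exist}. Fix integers $1=R_0<R_1<\dots<R_l$ with $l\ge1/\varepsilon$ and $R_{i+1}\ge2(n(R_i)r+1)/\varepsilon$. Choose one model of the family, and one $A$, that serve for all of $R_0,\dots,R_{l-1}$.

Let $f\colon C\to X$ be as in the statement. Put $h=\deg f^*H$ and $S=f^{-1}(D)$, and write $f^*D=\sum_{c\in S}v_c\,c$. Then $\sum v_c\le h$. So there is an $i<l$ such that the $v_c$ in the interval $(R_i,R_{i+1}]$ have sum at most $\varepsilon h$. Put $R=R_i$, $R'=R_{i+1}$ and $n=n(R)$.

The fibre $X$, the curve, the map and the points of $S$ are defined over a finitely generated ring. We may assume that this ring is smooth over $\Z$, that $C$ is smooth over it, and that $f^*D$ is supported on disjoint sections. We may also assume that $H^0(X,AH)\to H^0(C,f^*AH)$ is injective in every fibre. For every large $p$ the ring has a homomorphism to $W$. We fix a large $p$, in particular $p>R$, and work over $W$. Take $M$ large, so that $M\le2(nr+1)N$ and $b\le2\varepsilon N$. Let $P$ be as in Proposition~\ref{prop:exist}.

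Let $\xi$ be the image in $JX$ of the generic point of $JC$. By Proposition~\ref{prop:zeroX}, $\sigma:=\ord_\xi P$ is less than $b$. In each chart, expand $P$ at the deformed point $\xi_z$ given by
\[
x^i(\xi_z)=x^i(\xi)(1+z^i).
\]
By Lemma~\ref{lem:order}, the initial form is a nonzero rational section over $JC$ of $f^*(L\otimes S^a\Omega)$. Its coordinates in the basis $d\log x^i$ are among the coefficients of the expansion. We claim that these coefficients have weight at most $M$ in the jet variables of $C$, that they are regular outside $S$, and that at $c\in S$ they have pole order at most
\[
\theta_c=\begin{cases}N+b&\text{if }v_c\le R,\\(N+b)\,v_c&\text{if }R<v_c\le R',\\ M&\text{if }v_c>R'.\end{cases}
\]

Give the $z^i_j$ weight zero. By Lemma~\ref{lem:chain} and multiplicativity, $u_j(x^i)(\xi_z)$ has coefficients in $\cA_{C,S}$ of weight at most $jp^j$. So the coefficients of $P(\xi_z)$ lie in $\cA^M_{C,S}$. This gives the weight, the regularity and the third bound.

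For the other bounds, let $t$ be a local equation of $c$. Then $f^*x^i$ is $t^{v_i}$ times a unit, with $|v|=v_c$, and $\xi_z$ is defined over $k[[t_0]][t_1,\dots,t_n][[z]]$. The conditions on $P$ for $|v|=1$ say that $(x^1_0\cdots x^r_0)^{N+b}P$ is regular on $JU$. Evaluating at $\xi_z$ gives the second bound.

If $v_c\le R$, then $p\nmid v_1$. The unit $x^1(\xi_z)/t^{v_1}$ then has a $v_1$-th root, because its $0$-th component has one. So $\xi_z$ lifts to a point of $JU_v$ over the same ring, at which $s_0$ is $t_0$ times a unit. As $s_0^{N+b}P$ is regular on $JU_v$, the first bound follows.

Now $\Omega$ is a subbundle of a sum of copies of $H$, so $S^a\Omega$ is a subbundle of a sum of copies of $\sigma H$. Project the initial form to a copy where it is nonzero, and take its symbol with respect to the jet variables of $C$. We obtain a nonzero section on $C_k$ of
\[
f^*(L+\sigma H)+mK_C+\sum_{c\in S}\theta_c\,c,\qquad\text{for some }0\le m\le M.
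\]
Its degree is nonnegative. Using $M\le\varepsilon Nv_c$ for $v_c>R'$, we find
\[
N\deg f^*(K_X+D)\le2bh+2M\gen(C)+(N+b)\,\#S+(N+b)\,\varepsilon h+\varepsilon Nh .
\]
Since $\#S\le h$, this gives $\deg f^*(K_X+D)\le\#S+10\varepsilon h+4(nr+1)\gen(C)$. It remains to rescale $\varepsilon$ and enlarge $A$.
\end{proof}

\section{Finiteness of Kobayashi curves}\label{sec:proof}

\subsection{The main theorem}
\begin{theorem}\label{thm:main}
Consider the Kobayashi curves $Y=\Po/\Gamma$ over all totally real fields of degree at most $d$.
\begin{enumerate}
\item There is a constant $c(d)$ such that $|\chi(Y)|\le c(d)\,(\gen(Y)+1)$.
\item For every $e$, the curves of gonality at most $e$ have finitely many groups $\Gamma$, up to conjugation.
\end{enumerate}
\end{theorem}
\begin{proof}
By Lemma~\ref{lem:area}, a failure of either part gives an exceptional sequence. After passing to a subsequence we have maps $t\colon\overline Y\to C$, of a fixed degree $e$, with
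\begin{equation}\label{eq:small}
\gen(C)+1=o(|\chi(Y)|).
\end{equation}
Indeed, we take for $t$ either the identity or a map to $\pro^1$. Let $\kappa$ be as in Lemma~\ref{lem:thin}, and let $\DD,\cG,\Phi$ be as in Proposition~\ref{prop:fixed}.

Let $X^*$ be the Baily-Borel compactification of $X=\DD/\cG$, embedded by automorphic forms. The map $Y\to X$ extends to $\overline Y\to X^*$ by Borel's theorem. The degree of the hyperplane bundle on $\overline Y$ is a fixed multiple of the area of $Y$ for the pull-back of the Bergman metric~\cite{Mum}. Since $\|\varphi_j'\|\le\|\varphi_1'\|=1$, this degree is comparable to $|\chi(Y)|$. By Part~2 of Proposition~\ref{prop:fixed}, the degree of the image of $Y$ tends to infinity. The fibres of $t$ define a map
\[
f\colon C\to\Sym^eX^*
\]
of degree $O(|\chi(Y)|)$.

\medskip\noindent\emph{A minimal bounded family.} Let $r$ be the least integer such that infinitely many of the curves $f(C)$ lie in irreducible $r$-dimensional subvarieties of bounded degree, and pass to these. By minimality, $f(C)$ eventually lies in no subvariety of smaller dimension and of given degree. Subvarieties of bounded degree are the fibres of finitely many algebraic families. So we may assume that ours are fibres of one family over an irreducible base $\cB$, at points that eventually leave every proper closed subset of $\cB$. In particular we are free to shrink $\cB$.

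Let $X'=\DD/\cG'$ for a torsion-free normal subgroup $\cG'\subset\cG$ of finite index. Remove a proper closed subset from the total space of the family, resolve singularities, and shrink $\cB$. We obtain a smooth projective family of snc pairs $(Z,D)$, birational to our subvarieties and mapping to them, with the following properties. The complement $U=Z\setminus D$ embeds in $\Sym^eX$. Its reduced preimage $U'\subset X'^e$ is finite \'etale over $U$. The first projection $U'\to X'$ has locally constant rank. In particular the preimage $\widetilde U\subset\DD^e$ is a submanifold that covers $U$.

Eventually $f$ lifts to a map $f\colon C\to Z$ whose image is not in $D$. Let $H$ be relatively very ample on the family. The pull-back of an ample bundle of $\Sym^eX^*$ is big. So after shrinking $\cB$, a multiple of it is $H$ plus a relative effective divisor. This divisor eventually does not contain $f(C)$, and hence
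\begin{equation}\label{eq:degH}
\deg f^*H=O(|\chi(Y)|).
\end{equation}

\medskip\noindent\emph{The normal bundle.} Put $S=f^{-1}(D)$. Near a point of $C\setminus S$, the map $f$ lifts to $\widetilde U$ as
\[
w\mapsto\bigl(\Phi(\tau_1(w)),\dots,\Phi(\tau_e(w))\bigr).
\]
The $\tau_i$ are holomorphic, since they are coordinates of the lift. They satisfy $t(\tau_i(w))=w$, where we view $t$ as a map on $\Po$. Hence $f$ is an immersion outside $S$. At a point of $S$ the logarithmic differential of $f$ is also nonzero, since some contact order is positive. So
\[
\cN=f^*T_Z(-\log D)\big/T_C(-\log S)
\]
is a vector bundle of rank $r-1$.

A tangent vector of $U$ at $f(w)$ is a tuple of symmetric matrices $\xi_i\in T_{\Phi(\tau_i)}\DD$. Let $\eta_i\in T_{\tau_i}\Po$ be the upper left entry of $\xi_i$, in the coordinates of Proposition~\ref{prop:fixed}. Consider two kinds of linear forms:
\begin{enumerate}
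\item[(a)] the entries of the matrices $\xi_i-d\Phi(\eta_i)$;
\item[(b)] the differences $dt(\eta_i)-dt(\eta_1)\in T_wC$.
\end{enumerate}
Their common kernel is the tangent line of $C$, so they span the dual of $\cN$.

Eventually some form of kind (a) is not identically zero. Otherwise the first projection would have rank one on a component of $U'$ that contains a lift of the curve. The image of $Y$ would then lie in a curve of bounded degree, which we have excluded. In particular $r\ge2$. Choose $r-1$ forms that are generically independent, with at least one of kind (a).

We measure the $(k,l)$ entry in (a) by the invariant norm
\[
|\cdot|^2\big/\bigl(\im\varphi_{j_k}(\tau_i)\,\im\varphi_{j_l}(\tau_i)\bigr),
\]
and the forms (b) by a smooth metric on $C$. The determinant of the chosen forms defines a singular metric on $\det\cN$. This metric becomes single-valued on the Galois closure of $\overline Y\to C$.

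Local generators of $\det\cN$ have bounded norm near $S$. To see this, note that near a point of $D$ the set $U$ is a product of discs and punctured discs. Its universal cover maps holomorphically to $\DD^e$. By the Schwarz lemma, logarithmic vector fields therefore have bounded Bergman length. Moreover $d\Phi$ and $dt$ are bounded for the hyperbolic metric of $\Po$.

It follows that the points of $S$, like the zeros of the determinant, contribute nonpositively to the degree of $\cN$ in the Poincar\'e-Lelong formula. We divide all degrees on the Galois closure by its degree over $C$. Each form of kind (b) then contributes $\deg T_C\le2$. By~\eqref{eq:curv} and Lemma~\ref{lem:thin}, each form of kind (a) contributes
\[
-\frac1{4\pi e}\int_Y\bigl(\|\varphi_{j_k}'\|^2+\|\varphi_{j_l}'\|^2\bigr)\ \le\ -\frac\kappa e\,|\chi(Y)| .
\]
Therefore
\begin{equation}\label{eq:lower}
\deg f^*(K_Z+D)=2\gen(C)-2+\#S-\deg\cN\ \ge\ \#S+\frac\kappa e\,|\chi(Y)|-2r .
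\end{equation}

\medskip\noindent\emph{Conclusion.} Fix $\varepsilon>0$ and apply Theorem~\ref{thm:vojta} to the family of pairs $(Z,D)$. By the minimality of $r$, its hypothesis on $f(C)$ eventually holds. Comparing with~\eqref{eq:lower}, the terms $\#S$ cancel, and we get
\[
\frac\kappa e\,|\chi(Y)|\le\varepsilon\deg f^*H+A\gen(C)+2r .
\]
For small $\varepsilon$ this contradicts~\eqref{eq:small} and~\eqref{eq:degH}.
\end{proof}

\begin{corollary}\label{cor:comm}
The Fuchsian lattices of genus at most $h$ with a modular embedding over a field of degree at most $d$ form finitely many commensurability classes, up to conjugation. In particular this holds for the lattice Veech groups of genus at most $h$ whose trace field has degree at most $d$.
\end{corollary}
\begin{proof}
Such a lattice has finite index in the group of a Kobayashi curve. That curve has genus at most $h$, so its gonality is at most $h+1$. A lattice Veech group has a modular embedding over its trace field by M\"oller's theorem~\cite{Mo}.
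\end{proof}

\begin{corollary}\label{cor:Deuring}
The Kobayashi curves of bounded genus in Hilbert modular varieties of dimension $g$ have finitely many signatures, trace fields and Lyapunov spectra.
\end{corollary}
\begin{proof}
There are finitely many groups, hence finitely many signatures and trace fields. The number $(1-\lambda_j)|\chi(Y)|$ is the degree of the divisor of $\varphi_j'$ on the orbifold $Y$ (see~\cite{MZ,BL}). It is therefore bounded and has bounded denominator.
\end{proof}

For a non-compact genus zero curve and a good prime $p$, the $j$-th partial Hasse invariant has a divisor of degree $\frac12|\chi(Y)|(p\lambda_{j'}-\lambda_j)$, where the index $j'$ depends on the splitting of $p$ in $F$~\cite{B,BL}. By Corollary~\ref{cor:Deuring}, only finitely many of these formulae occur in each dimension.

\begin{corollary}\label{cor:points}
Fix $d$ and $e$. Apart from finitely many conjugacy classes of groups $\Gamma$, a Kobayashi curve as in Theorem~\ref{thm:main} has only finitely many points of degree at most $e$ over any number field over which it is defined.
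\end{corollary}
\begin{proof}
A curve with infinitely many such points has gonality at most $2e$, by a theorem of Frey~\cite{Fr}.
\end{proof}

\subsection{Examples: the role of the hypotheses}
\subsubsection*{The degree of the field}
The triangle groups $\Delta(2,m,\infty)$ have modular embeddings~\cite{CW} and genus zero, and the degrees of their trace fields tend to infinity. So Part~2 of Theorem~\ref{thm:main} fails if $d$ is not bounded.

\subsubsection*{The genus and the gonality}
For $d=2$ the Weierstrass curves $W_D$ give infinitely many commensurability classes~\cite{Mc}. So a bound on $d$ alone does not give finiteness.

\subsubsection*{Products of modular curves}
Identify $\Po/\Gamma(2)$ with $\pro^1\setminus\{0,1,\infty\}$, and let $Y_m$ be the complement of the $m$-th roots of unity in $\C^\times$. The map $x\mapsto(x^m,x)$ embeds $Y_m$ in $(\Po/\Gamma(2))^2$, and its first component is a covering. So $Y_m$ is a Kobayashi geodesic of genus zero with $m+2$ cusps, and the theorem fails for the algebra $\Q\times\Q$ in place of a field. Here $\lambda_2=1/m$ tends to zero. Lemma~\ref{lem:thin} excludes this over a field, because the relation $\tr[a,b]\ne2$ is preserved by Galois conjugation.

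\end{document}
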